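# Undetectable defects in sceneries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random walk moves on a two-coloured lattice, and we see only the colours it visits. We show that a change of colour at a single site can be undetectable, although the walk visits that site infinitely often. On $\mathbb Z^2$ this happens already for a periodic colouring. On $\mathbb Z$, where single defects are known to be detectable in periodic colourings and in almost all colourings, we construct two inequivalent colourings that differ at exactly one site and cannot be distinguished. The same construction, followed by an amplification step, shows that reconstructing a colouring of the $n$-cycle can require $\exp(\exp(c\sqrt{\log n}))$ observations. So reconstruction is impossible in polynomial, or even quasipolynomial, time.

## 1. Introduction

A *scenery* is a map $\xi$ from the vertices of a graph to $\{0,1\}$. Its *record* along a random walk $S$ is the sequence $(\xi(S_t))_t$. Two sceneries are *equivalent* if a graph automorphism takes one to the other. They can be told apart almost surely from one record only if the laws of their records are mutually singular. The *single-defect problem* asks whether two sceneries that differ at exactly one site can be told apart.

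### Previous results

For simple random walk on $\mathbb Z$, Howard [H1, H2] proved that inequivalent periodic sceneries can be distinguished, and that a single defect in a periodic scenery can always be detected. Kesten [K2] asked what happens in two dimensions; see the account in [M, §1].

Benjamini and Kesten [BK] showed that a fixed scenery on $\mathbb Z$ or $\mathbb Z^2$ can be distinguished from almost every other. Kesten [K1] showed that a single defect can be detected in almost every scenery on $\mathbb Z$ with enough colours, and Matzinger [M] proved this for two colours. In the other direction, Lindenstrauss [L] constructed uncountably many pairwise indistinguishable sceneries on $\mathbb Z$. To my knowledge, no undetectable single defect was known for simple random walk on $\mathbb Z$ or $\mathbb Z^2$.

On a cycle, every scenery can be reconstructed up to equivalence from an infinite record [H1, H2, BK]. Answering a question of Benjamini, Matzinger and Rolles [MR1, MR2] showed that a finite piece of an i.i.d. scenery on $\mathbb Z$ can be reconstructed from polynomially many observations. Whether polynomial time suffices for *every* scenery on a cycle is mentioned as open, though not studied, in [GG]. I know of no earlier superpolynomial lower bound.

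### New results

Howard's single-defect theorem fails in the plane.

**Theorem 1.** *Let $\xi(x_1,x_2)=x_1 \bmod 2$ on $\mathbb Z^2$, and let $\eta$ be $\xi$ with the colour of the origin changed. For simple random walk from any starting point, the law of $(\eta(S_t))_{t\ge1}$ is absolutely continuous with respect to that of $(\xi(S_t))_{t\ge1}$, with a square-integrable density.*

On the line, the theorems of Howard, Kesten and Matzinger do not extend to all sceneries. For $0\le h<1$, the *$h$-walk* stays put with probability $h$ and moves by $+1$ or $-1$ with probability $(1-h)/2$ each. Simple random walk is the case $h=0$.

**Theorem 2.** *Let $0\le h<1$ and $0<\delta<1$. There are inequivalent sceneries $\xi,\eta$ on $\mathbb Z$, differing at exactly one site, whose infinite records along the $h$-walk from $0$ have laws at total variation distance at most $\delta$.*

In both theorems the defect is completely forgotten in the long run. For any common starting point, the total variation distance between the records after time $n$ tends to $0$ (Proposition 7).

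**Theorem 3.** *Let $0\le h<1$. There is $c>0$ such that, for all large $n$, there are $2^{\lfloor\sqrt n\rfloor}$ pairwise inequivalent sceneries on $\mathbb Z/n\mathbb Z$ with the following property. For the $h$-walk started at $0$, or at a uniform vertex, the laws of their first*
$$T=\left\lfloor \exp\big(\exp(c\sqrt{\log n})\big)\right\rfloor$$
*observations are pairwise within total variation distance $2n^{-1/4}$.*

Hence any procedure using $T$ observations succeeds with probability at most $2^{-\lfloor\sqrt n\rfloor}+2n^{-1/4}$ on some scenery. Note that $T$ eventually exceeds $\exp((\log n)^C)$ for every $C$. For comparison, the related problem of worst-case trace reconstruction needs $n^{\Omega(\log\log n)}$ samples [O], but has a quasipolynomial upper bound [BVW]. Theorem 3 excludes such an upper bound for sceneries. I do not claim that its rate is optimal.

### Method

The starting point is the idea of Gross and Grupel [GG]. They call a scenery *locally biased* if every vertex has the same proportion of neighbours of each colour. The next observation then has the same law wherever the walk is, so the record is i.i.d. (See also [vH], and an example in [FTY].)

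Theorem 1 hides a defect in a locally biased scenery. Its proof is a second-moment argument of the kind used for random coin tossing in [HK, LPP].

On the line, exact local bias forces periodicity, so Howard's theorem applies. We therefore construct sceneries that are approximately locally biased at a coarse scale, and iterate. Using infinitely many scales is in the spirit of [L]. For Theorem 3 we nearly square the error at each scale, using the classical pigeonhole solution of the Prouhet–Tarry–Escott problem.

## 2. Proof of Theorem 1

Under $\xi$, every site has two neighbours of each colour. So the law $P$ of $(\xi(S_t))_{t\ge1}$ is that of fair coin tosses. Under $\eta$, the four neighbours of the origin each have three neighbours of colour $1$ and one of colour $0$. All other sites remain balanced.

Let $Q$ be the law of $(\eta(S_t))_{t\ge1}$. It suffices to bound the likelihood-ratio martingale in $L^2(P)$, that is, to show
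$$\sup_t\ 2^t\sum_{y\in\{0,1\}^t}Q(y)^2<\infty, \tag{1}$$
where $Q(y)$ is the probability that the record begins with $y$.

**The pair graph.** Let $\Gamma$ have vertex set $\{(x,x'):\eta(x)=\eta(x')\}$. Two pairs are adjacent when their first components are adjacent in $\mathbb Z^2$ and so are their second components. Every vertex has degree $8$, except for the eight vertices of
$$\Lambda=\{(\pm e_1,\pm e_1),\ (\pm e_2,\pm e_2)\},$$
which have degree $3^2+1^2=10$.

The expression in (1) equals $8^{-t}$ times the number of walks of length $t$ in $\Gamma$ from $(S_0,S_0)$. If $Z$ is simple random walk on $\Gamma$ from that vertex, this is
$$\mathbb E\prod_{s<t}\frac{\deg Z_s}{8}\ \le\ \mathbb E\,(5/4)^V,$$
where $V$ is the total number of visits of $Z$ to $\Lambda$.

For $v,v'\in\Lambda$, let $\Pi(v,v')$ be the probability that the walk from $v$ returns to $\Lambda$, and first does so at $v'$. By reversibility, $\Pi$ is symmetric. Also $\mathbb P(V>k)\le\sqrt8\,\|\Pi\|^k$, with the Euclidean operator norm. So it suffices to prove $\|\Pi\|<4/5$.

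For a function $f$ on a graph, write $\mathcal E(f)=\sum_{\{v,v'\}}(f(v)-f(v'))^2$, summed over edges.

**A quarter-space estimate.** Let $W=\mathbb Z_{\ge0}^2\times\mathbb Z$. We claim that there is $R<1/2$ such that
$$f(0)^2\le R\,\mathcal E_W(f)\quad\text{for all finitely supported } f. \tag{2}$$

Let $G$ be the Green function of simple random walk on $\mathbb Z^3$. Let $G_0,G_1,G_2$ be its values at $(0,0,0)$, $(1,0,0)$, $(1,1,0)$, and put $R=(G_0+2G_1+G_2)/6$.

Extend $f$ to $\mathbb Z^3$ by reflecting in the planes $x_1=-\frac12$ and $x_2=-\frac12$. The extension has energy $4\mathcal E_W(f)$. Let $\mu$ be the indicator of the four images of $0$, which form a unit square. The function $g=G*\mu/6$ satisfies $\sum_{x'\sim x}(g(x)-g(x'))=\mu(x)$, and its energy is $\langle\mu,g\rangle=4R$. Summation by parts and Cauchy–Schwarz give $(4f(0))^2\le 4\mathcal E_W(f)\cdot4R$, which is (2).

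The equation for $G$ at $0$ gives $G_1=G_0-1$. Harmonicity at $(1,0,0)$ gives $6G_1\ge G_0+4G_2$. Watson's evaluation [W], $G_0=1.51638\ldots$, shows that $G_0<26/17$. Therefore
$$R\le\frac{17G_0-14}{24}<\frac12 .$$

**Sixteen disjoint quarter-spaces.** For $z\in\mathbb Z^4$ put
$$\Phi(z)=\big((z_1+z_3,\ z_2+z_4),\ (z_1-z_3,\ z_2-z_4)\big).$$
The two components have the same $\xi$-colour. If $|z_1|\ne|z_3|$ or $|z_2|\ne|z_4|$, neither component is the origin, so $\Phi(z)\in\Gamma$. On such points $\Phi$ is injective and preserves adjacency. It maps the eight unit vectors $\pm\mathbf e_i$ of $\mathbb Z^4$ onto $\Lambda$.

For $i\in\mathbb Z/4\mathbb Z$ and signs $\sigma,\sigma'$, consider
$$\{z:\ \sigma z_i\ge1,\ \ \sigma'z_{i+1}\ge1,\ \ z_{i+3}=0\}.$$
These sixteen sets are pairwise disjoint and contain no unit vector. On each of them $|z_{i+1}|\neq|z_{i+3}|$. Each is a copy of $W$ with root $\sigma\mathbf e_i+\sigma'\mathbf e_{i+1}$. Each root is adjacent to two unit vectors, and each unit vector to four roots. Use $\Phi$ to regard all of this as a subgraph of $\Gamma$.

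Let $f$ be finitely supported on $\Gamma$. For a root $\rho$ adjacent to $v\in\Lambda$, Cauchy–Schwarz gives
$$(f(v)-f(\rho))^2+\frac{f(\rho)^2}{2R}\ge\frac{f(v)^2}{1+2R}.$$
Sum over the $32$ such edges of the subgraph and apply (2) to each quarter-space:
$$\mathcal E_\Gamma(f)\ge\lambda\sum_{v\in\Lambda}f(v)^2,\qquad \lambda=\frac4{1+2R}>2. \tag{3}$$

**Conclusion.** Let $\varphi:\Lambda\to\mathbb R$, and let $F\supset\Lambda$ be a finite set of vertices. Let $f(v)$ be the expected value of $\varphi$ at the first visit to $\Lambda$ by the walk from $v$, counted as $0$ if the walk is outside $F$ first. Then $f=\varphi$ on $\Lambda$, $f$ is harmonic on $F\setminus\Lambda$, and $f=0$ off $F$. Hence
$$\mathcal E_\Gamma(f)=10\,\langle\varphi,(I-\Pi_F)\varphi\rangle,$$
where $\Pi_F$ is the return matrix of the walk killed on leaving $F$.

Let $F$ increase to $\Gamma$. By (3), the largest eigenvalue of $\Pi$ is at most $1-\lambda/10<4/5$. Since $\Pi$ is symmetric with nonnegative entries, this eigenvalue is its norm. ∎

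## 3. Approximate local bias on the line

A *block* of length $\ell\ge1$ is a map $a:\{0,\dots,\ell\}\to\{0,1\}$ with $a(0)=a(\ell)=0$. Its reversal is $\bar a$. Blocks are concatenated by identifying endpoints, so lengths add.

We use signed measures on finite binary words, with the $\ell^1$ norm $\|\cdot\|$. Their product is induced by concatenation of words, and satisfies $\|\mu\nu\|\le\|\mu\|\,\|\nu\|$.

Given blocks $c,c'$ of length $\ell$, colour $[-\ell,\ell]$ by $\bar c\,c'$. Run the $h$-walk from $0$ until the time $\tau$ when it hits $\pm\ell$. Define
$$K(c,c')(y)=\mathbb P(\text{the colours at times }1,\dots,\tau\text{ form the word }y,\ \text{ and } S_\tau=\ell).$$
This measure has mass $1/2$. By symmetry, the corresponding measure for exit at $-\ell$ is $K(c',c)$. For blocks $a,b$ of equal length, set
$$D(a,b)=\max_{c,c'\in\{a,b\}}\max\big\{\|K(c,c')-K(a,a)\|,\ \|K(\bar c,\bar c')-K(\bar a,\bar a)\|\big\}.$$

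An *accordion* over $\{a,b\}$ is given by a sequence $c_i\in\{a,b\}$. It colours *slot* $i$, the interval $[i\ell,(i+1)\ell]$, by $c_i$ for even $i$ and by $\bar c_i$ for odd $i$. The site $i\ell$ is *junction* $i$. A *coarse step* runs the walk from a junction until it reaches an adjacent junction.

At an even junction $i$, the measures for a coarse step to the right and to the left are $K(c_{i-1},c_i)$ and $K(c_i,c_{i-1})$. At an odd junction the same holds with both blocks reversed. Define probability measures $\kappa_i=2K(a,a)$ for even $i$, and $\kappa_i=2K(\bar a,\bar a)$ for odd $i$. We obtain our substitute for local bias.

> **(LB)** In any accordion over $\{a,b\}$, the joint law of the record and direction of a coarse step from junction $i$ is within total variation distance $D(a,b)$ of $\kappa_i\otimes\mathrm{Unif}\{\pm1\}$.

**Dilation.** For a block or scenery $a$, define $\tilde a(2i)=a(i)$ and $\tilde a(2i+1)=0$. If $S$ is simple random walk from $0$, then $S_{2t}/2$ is a $\frac12$-walk. The record of $\tilde a$ along $S$ is the record of $a$ along this $\frac12$-walk, with zeros interleaved. In particular, $D(\tilde a,\tilde b)$ for $h=0$ equals $D(a,b)$ for $h=\frac12$.

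**Couplings.** All couplings below are built from successive moves. In each move, conditionally on the joint past, each walk is extended by an $h$-walk stopped at a fixed time or a hitting time. By the strong Markov property, both marginals are $h$-walks. If a coupling *fails*, the walks continue independently.

## 4. Moving an interface

Throughout this section $0<h<1$.

**Lemma 4 (slipping).** *Let $\zeta$ be an $\ell$-periodic scenery, let $S_0\equiv S_0'\pmod\ell$, and let $\Delta\in\ell\mathbb Z$. The walks $S,S'$ can be coupled so that they see the same colours of $\zeta$ until an almost surely finite time at which $S-S'=\Delta$. The coupling is invariant under translation by $\ell$.*

*Proof.* Choose $x$ with $\zeta(x)\ne\zeta(x+1)$. Let $\gamma$ be the path $x,x+1,\dots,x+\ell$. Let $\gamma'$ be the path inside $\{x,x+1\}$ with the same colours; it begins and ends at $x$. If $\zeta$ is constant, take any $x$ and let $\gamma'$ stay at $x$. Since $h>0$, both paths have probability at least some $p>0$.

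When the walks are not congruent to $x$ modulo $\ell$, let them take the same step. When they are, let both take $\ell$ steps, as follows. With probability $p$ they use the increments of $(\gamma,\gamma')$. With probability $p$ they use those of $(\gamma',\gamma)$. Otherwise they use equal increments, drawn from the remaining mass.

The marginals are correct, the colours agree, and the walks are congruent after each move. Infinitely many moves are of the second kind. Along those moves, $(S-S')/\ell$ is a symmetric nearest-neighbour walk with holding, so it hits $\Delta/\ell$. ∎

Fix blocks $u,v$ of the same length $\ell$. For $M\ge9$ divisible by $3$, put
$$U=u^{M+1}v^M,\qquad V=u^Mv^{M+1},\qquad H=M\ell/3,\qquad L=6H+\ell .$$
Both $U$ and $V$ have length $L$.

**Lemma 5.** *There are numbers $\beta_M\to0$, depending only on $u,v,h$, with the following properties.*

*(a) $D(U,V)\le4\beta_M$.*

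*(b) Let $\xi,\eta$ read $U,V$ on $[0,L]$, and let $x\in[H,L-H]$. A walk $S$ from $x$ on $\xi$ and a walk $S'$ from $x-\ell$ on $\eta$ can be coupled so that, with probability at least $1-\beta_M$, they first hit $\{0,L\}$ at the same time and place, having seen the same colours.*

*Proof.* Let $J$ be $[0,L]$ or $[-L,L]$. Let $\xi,\eta$ read $U,V$ on $[0,L]$ and agree on the rest of $J$. Then:

- (i) $\xi=\eta$ outside $(3H,3H+\ell)$;
- (ii) $\xi(x)=\eta(x-\ell)$ for $\ell\le x\le L$;
- (iii) on each of $[0,3H]$ and $[L-3H,L]$, both sceneries agree with one $\ell$-periodic scenery.

Put $I=[2H,L-2H]$, and repeat the following steps.

1. The walks are at the same site outside $I$. Move them together until they hit $I$ or an endpoint of $J$. In the latter case, stop.
2. Slip to $S-S'=\ell$, using Lemma 4 and the relevant periodic scenery from (iii).
3. Use equal increments until $S$ hits $\{H,L-H\}$.
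4. Slip to $S=S'$ in the same way, and return to step 1.

Declare failure if a slip takes more than $H/2$ units of time.

Since $H/2>\ell$, a successful slip keeps both walks in $(0,3H]$, or both in $[L-3H,L)$. So, in the absence of failure, the colours agree throughout. This follows from (i) in step 1, (iii) in steps 2 and 4, and (ii) in step 3. Moreover, neither walk reaches an endpoint of $J$ except in step 1.

Every slip begins at multiples of $\ell$, uses one of two periodic sceneries, and changes the offset by $\pm\ell$. Its duration therefore has one of four laws, none depending on $M$. So each slip fails with conditional probability at most some $\rho_M$, where $\rho_M\to0$.

After a successful step 4, the walks are at distance at least $H/2$ from $I$. By gambler's ruin, the next step 1 ends the procedure with probability at least $(H/2)/(2L)\ge1/28$. Whether we begin at step 1 or step 3, the expected number of slips is thus at most $56$. The failure probability is at most $\beta_M:=56\rho_M$.

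For (b), take $J=[0,L]$ and begin at step 3.

For (a), take $J=[-L,L]$, colour $[-L,0]$ by $\bar c$ with $c\in\{U,V\}$, and begin at step 1 at the origin. Considering the two exits gives
$$\|K(c,U)-K(c,V)\|\le2\beta_M,\qquad \|K(U,c)-K(V,c)\|\le2\beta_M .$$
Hence $\|K(c,c')-K(U,U)\|\le4\beta_M$ for $c,c'\in\{U,V\}$. The reversed blocks $\bar V=\bar v^{M+1}\bar u^M$ and $\bar U=\bar v^M\bar u^{M+1}$ have the same form. Enlarging $\beta_M$ to cover them proves (a). ∎

## 5. Proof of Theorem 2

The duration of the slip in Lemma 4 depends on the period. Near the defect we need a slip whose number of coarse steps does not depend on the blocks. Approximate local bias provides one.

**Lemma 6.** *For each $\delta>0$ there are $\varepsilon>0$ and an integer $T$ with the following property. Let $a,b$ be blocks of any common length $\ell$ with $D(a,b)\le\varepsilon$. Let $S,S'$ start at the same junction of two accordions over $\{a,b\}$, which extend at least $T$ slots on either side. The walks can be coupled so that, with probability at least $1-\delta$, they reach $S-S'=2\ell$ within $T$ coarse steps, with identical records.*

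*Proof.* Let $\sigma_k,\sigma_k'$ be independent fair signs. By recurrence, we can choose $T$ so that the partial sums of $\sigma_k-\sigma_k'$ hit $2$ within $T$ steps with probability at least $1-\delta/2$. Put $\varepsilon=\delta/(4T)$.

Before the $k$th coarse step, the two walks are at junctions of the same parity $i$. Sample a word $Y_k$ from $\kappa_i$, independently of the signs and the past. By (LB), we can make the record and direction of $S$ equal $(Y_k,\sigma_k)$, and those of $S'$ equal $(Y_k,\sigma_k')$, except with probability $2\varepsilon$. Equal records have equal lengths, so the clocks remain synchronized. The total failure probability is at most $\delta/2+2T\varepsilon=\delta$. ∎

First suppose $h>0$.

**Construction.** For $j\ge1$, put $\delta_j=2^{-j-1}\delta$, and let $\varepsilon_j,T_j$ be given by Lemma 6 for $\delta_j$. Start with $a_0=000$ and $b_0=010$. Given $a_j,b_j$ of length $\ell_j$, define
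$$u_j=a_j\bar a_j,\qquad v_j=b_j\bar a_j,\qquad a_{j+1}=u_j^{M_j+1}v_j^{M_j},\qquad b_{j+1}=u_j^{M_j}v_j^{M_j+1}.$$
Here $M_j\ge\max(9,j)$ is a multiple of $3$. By Lemma 5 applied to $(u_j,v_j)$, we can take it so large that:

- $D(a_{j+1},b_{j+1})\le\varepsilon_{j+1}$;
- if $j\ge1$, then $M_j\ge T_j$ and the failure probability in Lemma 5(b) is at most $\delta_j$.

The blocks $a_{j+1},b_{j+1}$ are accordions over $\{a_j,b_j\}$ with slots $0,\dots,4M_j+1$. They differ only in slot $2M_j$, where they read $a_j$ and $b_j$. By induction, they differ at exactly one site.

Choose intervals $J_1\subset J_2\subset\cdots$ of lengths $\ell_1,\ell_2,\dots$ so that $J_1=[0,\ell_1]$ and $J_j$ is slot $2M_j$ of $J_{j+1}$. Their union is $\mathbb Z$. Define $\xi$ and $\eta$ by requiring that they read $a_j$ and $b_j$ on $J_j$ for every $j$. These requirements are consistent, and $\xi,\eta$ differ at exactly one site $z$.

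**Coupling.** Suppose both walks are at the same endpoint of $J_j$, as they are initially for $j=1$. Use coordinates in which $J_{j+1}=[0,L]$. In the notation of Lemma 5, we have $L=(4M_j+2)\ell_j$ and $H=2M_j\ell_j/3$.

Apply Lemma 6. Except with probability $\delta_j$, the records agree until $S-S'=2\ell_j$, which is the length of $u_j$. Since $T_j\le M_j$, at that time
$$S\in[M_j\ell_j,\ (3M_j+1)\ell_j]\subset[H,L-H].$$
Now apply Lemma 5(b). Except with further probability $\delta_j$, the records agree until both walks are at the same endpoint of $J_{j+1}$.

Repeat this for every $j$. The infinite records agree except with probability $\sum_{j\ge1}2\delta_j=\delta$.

**Inequivalence.** Suppose $\eta(x)=\xi(s-x)$ for all $x$. Taking $x=z$ gives $\xi(s-z)\ne\xi(z)$, so $s-z\ne z$. Taking $x=s-z$ then gives $\xi(s-z)=\eta(s-z)=\xi(z)$, a contradiction.

Suppose instead $\eta(x)=\xi(x+s)$ for all $x$. Then $s\neq0$, and $\xi$ is eventually periodic to the right. So the numbers of ones in any two intervals of equal length to the right of $z$ differ by a bounded amount. But to the right of $z$, the scenery $\xi$ contains every $b_{j+1}$, and hence both $u_j^{M_j}$ and $v_j^{M_j}$. These have equal length, and their numbers of ones differ by $M_j\to\infty$. This is again a contradiction.

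For $h=0$, dilate the sceneries constructed for $h=\frac12$. They still differ at one site, the distance between the laws of their records is unchanged, and the same inequivalence argument applies. ∎

**Proposition 7.** *In Theorems 1 and 2, for every common starting point, the total variation distance between the laws of $(\xi(S_t))_{t\ge n}$ and $(\eta(S_t))_{t\ge n}$ tends to $0$ as $n\to\infty$.*

*Proof.* First use a starting point for which the laws $P,Q$ of the records from time $1$ are not singular. A tail event of the record is invariant under finite permutations of the increments. By the Hewitt–Savage law, it has probability $0$ or $1$ under each of $P,Q$. Since they are not singular, they agree on the tail $\sigma$-field.

Let $\mu=(P+Q)/2$ and $f=d(P-Q)/d\mu$. Let $\mathcal F_n$ be generated by the observations from time $n$ on. The distance in question is $\frac12\mathbb E_\mu\big|\mathbb E_\mu[f\mid\mathcal F_n]\big|$, which tends to $0$ by reverse martingale convergence.

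This covers Theorem 1, and the starting point $0$ in Theorem 2. If $h>0$ or $x$ is even, walks from $x$ and $0$ can be coupled to coalesce, so the conclusion transfers to $x$. If $h=0$ and $x$ is odd, condition on the first step. ∎

## 6. Proof of Theorem 3

The next lemma nearly squares $D$, while multiplying the length by only a power of $\log(1/D)$. It holds for every $h\in[0,1)$.

**Lemma 8.** *There is an absolute constant $r_0$ with the following property. Let $r\ge r_0$ be an integer, and let $a\ne b$ be blocks of length $\ell$ with $D(a,b)\le e^{-r}$. Then there are blocks $A\ne B$, of equal length at most $r^8\ell$, with $D(A,B)\le e^{-\lceil3r/2\rceil}$.*

*Proof.* Put
$$\varepsilon=e^{-r},\qquad m=r^3,\qquad M=32m^2r+2,\qquad N=2M+2m.$$
For large $r$ we have $N\le r^8$ and $(m^r+1)^r<2^m$. By pigeonhole, there are distinct $X,Y\subset\{0,\dots,m-1\}$ such that $\chi=\mathbf 1_X-\mathbf 1_Y$ satisfies
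$$\sum_z\chi(z)z^k=0\qquad(0\le k<r). \tag{4}$$
Let $A$ be the accordion with slots $0,\dots,N-1$ in which $c_i=b$ exactly when $i\in M+2X$. Define $B$ in the same way from $Y$. Then $A\neq B$.

Let $C,C'\in\{A,B\}$. We compare $K(C,C')$ with $K(A,A)$, and $K(\bar C,\bar C')$ with $K(\bar A,\bar A)$. The same argument handles both comparisons.

Since $N$ is even, the colouring of $[-N\ell,N\ell]$ is in each case an accordion over $\{a,b\}$. In each half, its $b$-slots form a set $\{i_0+2\omega z:z\in Z\}$ with $Z\in\{X,Y\}$. The integer $i_0$ and the sign $\omega$ do not depend on $Z$. No two $b$-slots are adjacent. For every $0\le z<m$, both junctions of slot $i_0+2\omega z$ are at least $M$ slots from junctions $0$ and $\pm N$.

**Expansion.** Given its direction $\sigma$, a coarse step from junction $i$ has record law $\kappa_i+E(i,\sigma)$, where $\|E(i,\sigma)\|\le2\varepsilon$. The term $E(i,\sigma)$ vanishes unless $i$ is an endpoint of a $b$-slot. In that case it depends only on the half, on whether $i$ is the left or right endpoint, and on $\sigma$. This gives eight classes.

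The junctions visited form a simple random walk $\gamma$ from $0$, stopped at the time $\tau$ when it hits $\pm N$. Since $\gamma_s\equiv s\pmod2$, the measure $K$ under consideration equals
$$\mathbb E\Big[\mathbf 1_{\{\gamma_\tau=N\}}\prod_{s=0}^{\tau-1}(\kappa_s+E_s)\Big],\qquad E_s=E(\gamma_s,\gamma_{s+1}-\gamma_s),$$
with the product taken in increasing order of $s$.

Telescope the product twice. This gives $\prod_s\kappa_s$, the terms with exactly one factor $E_s$ and all other factors $\kappa$, and $\binom\tau2$ further terms. Each further term has two factors of type $E$, and all its other factors are probability measures. Since $\mathbb E\tau^2=(5N^4-2N^2)/3\le2N^4$, we obtain
$$K=K_0+K_1+K_2,\qquad\|K_2\|\le4N^4\varepsilon^2. \tag{5}$$
The term $K_0$ does not depend on $C,C'$. If $p_s$ is the transition kernel of simple random walk killed at $\pm N$, then
$$K_1=\frac14\sum_{s,t\ge0}\sum_{i,\sigma}p_s(0,i)\,p_t(i+\sigma,N-1)\ \kappa_0\cdots\kappa_{s-1}\,E(i,\sigma)\,\kappa_{s+1}\cdots\kappa_{s+t+1}.$$
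For fixed $s,t$, the product of measures is constant within each of the eight classes. Hence the two values of $K_1$ being compared differ in norm by at most $8\cdot\frac14\cdot2\varepsilon\,\Sigma=4\varepsilon\Sigma$. Here $\Sigma$ is the maximum, over the classes, of
$$\sum_{s,t\ge0}\Big|\sum_z\chi(z)\,p_s(0,i_1+2\omega z)\,p_t(i_1+\sigma+2\omega z,N-1)\Big|, \tag{6}$$
where $i_1\in\{i_0,i_0+1\}$. Only terms with $s,t\ge M-2$ can be nonzero.

**Cancellation.** Let $\Theta=\{\pi k/(2N):1\le k<2N\}$. The killed kernel is
$$p_s(x,y)=\frac1N\sum_{\theta\in\Theta}(\cos\theta)^s\sin(\theta(x+N))\sin(\theta(y+N)).$$
Put $\hat\chi(\phi)=\sum_z\chi(z)e^{\mathrm i\phi z}$ and $q(\theta,\theta')=\max_\pm|\hat\chi(2\theta\pm2\theta')|$. By the product formula for sines, the absolute value in (6) is at most
$$N^{-2}\sum_{\theta,\theta'\in\Theta}|\cos\theta|^s\,|\cos\theta'|^t\,q(\theta,\theta').$$
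We claim that
$$|\cos\theta\cos\theta'|^{M-2}\,q(\theta,\theta')\le m\varepsilon. \tag{7}$$

Suppose both angles are within $1/(4m)$ of $\{0,\pi\}$. Then $2\theta\pm2\theta'$ is within $1/m$ of $2\pi\mathbb Z$. Taylor's theorem and (4) give $q\le m/r!\le m\varepsilon$.

Otherwise, one of the cosines has absolute value at most $\cos(1/(4m))\le e^{-1/(32m^2)}$. Its $(M-2)$th power is at most $\varepsilon$, while $q\le m$. This proves (7).

For $\theta\in\Theta$ we have $(1-|\cos\theta|)^{-1}\le2N^2$. Summing the geometric series over $s,t\ge M-2$ gives
$$\Sigma\le N^{-2}\,(2N)^2\,(2N^2)^2\,m\varepsilon=16mN^4\varepsilon .$$
Together with (5), this yields
$$D(A,B)\le(64m+8)N^4\varepsilon^2\le72\,r^{35}e^{-2r}\le e^{-\lceil3r/2\rceil}$$
for large $r$. ∎

**Iteration.** Take $r_0$ to be an integer. Lemma 5(a), with $u=000$ and $v=010$, gives distinct blocks with $D\le e^{-r_0}$. For $h=0$ we use dilation.

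Apply Lemma 8 repeatedly, with $r_{j+1}=\lceil3r_j/2\rceil$. Then $(3/2)^j\le r_j\le2^jr_0$. After $j\ge1$ applications, the length is at most $e^{C_0j^2}$ for a constant $C_0=C_0(h)$, and $D\le\exp(-(3/2)^j)$.

Take $j=\lfloor\sqrt{(\log n)/(4C_0)}\rfloor$. For some $c>0$ and all large $n$, we get distinct blocks $a,b$ of length $\ell\le n^{1/4}$ with
$$D(a,b)\le\exp\big(-\exp(2c\sqrt{\log n})\big). \tag{8}$$

**The sceneries.** Let $k=\lfloor\sqrt n\rfloor$ and $g=(2k+1)\ell=o(n)$. Colour the arc $[0,g]$ by an accordion with slots $0,\dots,2k$. Set $c_i=a$ for even $i$, and choose $c_i\in\{a,b\}$ freely for odd $i$. Follow this arc by $2g$ ones, a single zero, and $3g$ ones. Colour all remaining sites zero. This gives $2^k$ distinct sceneries.

An automorphism taking one of them to another must preserve each of the two long runs of ones. It therefore fixes the single zero between them and both its neighbours, and so is the identity. Thus the sceneries are pairwise inequivalent.

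**The coupling.** Take two of these sceneries and start both walks at the same vertex. Declare failure if that vertex is interior to an odd slot. This has probability $0$ for the start at $0$, and at most $k\ell/n\le n^{-1/4}$ for the uniform start.

Whenever the walks are at an endpoint of an odd slot, let both make a coarse step. By (LB), their records and directions can be made equal except with probability $2D(a,b)$. At any other site, let them take one step together.

After each successful move, the walks are at the same site, that site is not interior to an odd slot, and the records agree. Each move takes at least one unit of time. By (8), the first $T$ observations therefore differ with probability at most
$$n^{-1/4}+2T\,D(a,b)\le2n^{-1/4}$$
for large $n$. ∎
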